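\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\m{\mathcal M}
\def\n{\mathcal N}
\def\C{\mathcal C}
\def\lip{{\rm Lip}}
\def\wT{\widehat T}
\numberwithin{equation}{section}

\begin{document}
\title{Closable measures and typical periodic optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structural theorem for ergodic optimization, valid for every continuous map of a compact metric space: for a generic Lipschitz function, either the maximizing measure is unique and periodic, or no ergodic maximizing measure satisfies a non-uniform closing lemma. The proof uses neither a Ma\~n\'e lemma nor Contreras' theorem, which it contains.

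For shift spaces this strengthens the Markov boundary theorem of Huang, Jenkinson, Xu \& Zhang: the typical maximizing measure is periodic or lifts to no countable graph. In particular the Dyck and Motzkin shifts, which coincide with their Markov boundaries, have typical periodic optimization.

For $C^{1+\theta}$ maps, the typical maximizing measure is periodic or non-hyperbolic. This gives typical periodic optimization for topological Collet--Eckmann rational maps, and generic zero entropy for all $C^{1+\theta}$ surface diffeomorphisms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

Let $T$ be a continuous self-map of a compact metric space $(X,d)$, and let $\lip(X)$ be the Banach space of real Lipschitz functions on $X$. An invariant probability measure is \emph{maximizing} for $f\in\lip(X)$ if no other gives $f$ a larger integral. Write $P(X,T)$ for the interior of the set of those $f$ whose maximizing measure is unique and supported on a periodic orbit. The system has \emph{typical periodic optimization (TPO)} if $P(X,T)$ is dense in $\lip(X)$.

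Following experiments of Hunt \& Ott \cite{HO}, Yuan \& Hunt \cite{YH} conjectured that uniformly hyperbolic systems have TPO. This was proved by Contreras \cite{Con} for open expanding maps, and by Huang, Lian, Ma, Xu \& Zhang \cite{HLMXZ} in general. A probabilistic version for shifts of finite type has since been obtained by Hao, Koval \& Li \cite{HKL}. Periodic optimization, or at least low complexity, is expected to be typical for many other chaotic systems (see \cite{Boc,Jen}). TPO is known for expanding Thurston maps \cite{LZ}, and for Collet--Eckmann unimodal maps under an additional assumption on the critical orbit \cite{GG}.

The closest predecessor of this article is the work of Huang, Jenkinson, Xu \& Zhang \cite{HJXZ}. They showed that on any shift space $X$, a typical Lipschitz function either lies in $P(X,\sigma)$ or has a maximizing measure supported on Thomsen's Markov boundary $\partial_MX$, and deduced TPO for sofic and eventually sofic shifts. They also showed that TPO can fail when periodic measures are dense, and later that it can fail under specification \cite{HJXZ2}. Their positive results come from a reduction to subshifts of finite type, and give no information when $\partial_MX=X$.

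Here we replace this condition on the support of a measure by a weaker condition on its typical orbits, which makes sense in every dynamical system.

\begin{defn}\label{closable}
Let $K\in\N$. An orbit segment $(x,n)\in X\times\N$ is \emph{$K$-closable} if either $d(x,T^nx)\ge1/K$, or there is a point $p=T^np$ in $X$ with
\begin{equation}\label{closing}
\sum_{i=0}^{n-1}d(T^ix,T^ip)\le K\,d(x,T^nx).
\end{equation}
An ergodic measure $\mu$ is \emph{closable}\footnote{This differs from the closeability of Gelfert \& Kwietniak \cite{GK}, which does not require a linear bound such as \eqref{closing}.} if there are $K\in\N$, a $\mu$-generic point $x$, and a set $G\subseteq\N_0$ of upper density at least $0.99$, such that $(T^ax,b-a)$ is $K$-closable for all $a<b$ in $G$. Let $\C(X,T)$ be the set of $f\in\lip(X)$ having a closable maximizing measure.
\end{defn}

The constant $K$ may depend on $\mu$, and nothing is assumed about other orbits. Periodic measures are closable, so $P(X,T)\subseteq\C(X,T)$. Our main result is that the converse holds generically.

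\begin{thm}\label{main}
For every continuous map $T$ of a compact metric space $X$, the set $\C(X,T)\setminus P(X,T)$ is meagre in $\lip(X)$.
\end{thm}

Since $\lip(X)$ is a Baire space and $P(X,T)$ is open, this yields a necessary and sufficient condition for TPO.

\begin{cor}\label{iff}
The system $(X,T)$ has TPO if and only if $\C(X,T)$ is residual in $\lip(X)$. In particular, it has TPO if all its ergodic measures are closable.
\end{cor}

For open expanding maps and locally maximal hyperbolic sets, Anosov's closing lemma makes all segments $K$-closable for a single $K$. So Corollary \ref{iff} contains the Lipschitz TPO theorems for these systems.

In a shift space, call a measure \emph{liftable} if it comes from an invariant measure on the paths of a countable labelled graph that reads only allowed words (see Definition \ref{liftdefn}).

\begin{thm}\label{symbolic}
Let $X$ be any shift space. For a residual set of $f\in\lip(X)$, either $f\in P(X,\sigma)$ or no ergodic maximizing measure of $f$ is liftable.
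\end{thm}

Every ergodic measure not supported on $\partial_MX$ is liftable, so Theorem \ref{symbolic} implies the periodic or boundary optimization theorem \cite[Thm.~9.13]{HJXZ}. It also applies inside the boundary. The Dyck and Motzkin shifts satisfy $\partial_MX=X$, so they are neither eventually sofic nor eventually fragile in the sense of \cite{HJXZ}. Ergodic optimization of continuous functions on these shifts was studied in \cite{STY}. For Lipschitz functions we prove:

\begin{thm}\label{dyck}
Every Dyck shift and every Motzkin shift has TPO.
\end{thm}

By a \emph{smooth system} we mean either a $C^{1+\theta}$ self-map $T$ of a compact interval $X$, or the restriction of a $C^{1+\theta}$ self-map $T$ of a closed Riemannian manifold to a compact set $X\supseteq T(X)$ containing all periodic orbits that lie in some neighbourhood of $X$. Here $0<\theta\le1$, critical points are allowed, and $X$ may be the whole manifold. An ergodic measure is \emph{hyperbolic} if its Lyapunov exponents are finite and non-zero.

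\begin{thm}\label{smooth}
Let $(X,T)$ be a smooth system, and let $0<\gamma\le1$. For a residual set of $\gamma$-H\"older functions on $X$, either the maximizing measure is unique and periodic, or no ergodic maximizing measure is hyperbolic. If every ergodic measure is hyperbolic or periodic, then TPO holds in the space of $\gamma$-H\"older functions.
\end{thm}

\begin{cor}\label{smoothcor}
The following hold in every H\"older space, including $\lip(X)$.
\begin{itemize}
\item[(a)] Topological Collet--Eckmann rational maps have TPO on their Julia sets. Collet--Eckmann S-unimodal maps with non-flat critical point have TPO.
\item[(b)] For every $C^{1+\theta}$ diffeomorphism of a closed surface, every $C^{1+\theta}$ interval map, and every rational map, all maximizing measures of a generic function have zero entropy.
\end{itemize}
\end{cor}

Part (a) removes the additional assumption of \cite{GG} for Collet--Eckmann maps. Part (b) extends the theorem of Morris \cite{Mor08} for shifts of finite type and expanding circle maps. For $C^\infty$ surface diffeomorphisms, the analogue for generic \emph{continuous} functions is due to Yang \& Zhang \cite{YZ}.

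One might hope that every function with a closable maximizing measure is a limit of functions in $P(X,T)$. This is false:

\begin{thm}\label{sharp}
There are a shift space $X$ and an open set $U\subseteq\lip(X)$, no member of which has a periodic maximizing measure, such that $U\cap\C(X,\sigma)\neq\emptyset$.
\end{thm}

Earlier TPO proofs penalise the distance to a well chosen periodic orbit \cite{YH,Con,HLMXZ}. We instead maximize a convex functional of the measure, which rewards concentration near finite sets of every cardinality at once. Linearising at a maximizer gives a perturbation for which a nearly optimal periodic orbit forces every maximizing measure to concentrate near about as many points as that orbit has. A count of return times shows that this is impossible for a non-periodic closable measure. The perturbation is in the spirit of variational principles such as Stegall's \cite{Ste}, and the concluding Baire argument follows \cite[\S5]{HJXZ}.

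Section \ref{prelim} collects preliminaries. The perturbation is constructed in Section \ref{perturb}, and Theorem \ref{main} is proved in Section \ref{structure}. Shift spaces are treated in Section \ref{shifts}, and smooth systems in Section \ref{pesin}. Section \ref{limits} proves Theorem \ref{sharp} and records what remains open.

\section{Preliminaries}\label{prelim}

\begin{notation}
Let $D$ be the diameter of $X$, which we assume positive. We write $|f|$ for the Lipschitz constant of $f$, and $\|f\|=|f|+\sup_X(\max(f,-f))$ for its norm in $\lip(X)$. Let $\m(X,T)$ be the weak$^*$ compact set of invariant Borel probability measures, and put
\[
\beta(f):=\max_{\mu\in\m(X,T)}\int f\,d\mu,\qquad S_nf:=\sum_{i=0}^{n-1}f\circ T^i .
\]
For $\n\subseteq\m(X,T)$, let $\lip^\n$ be the set of $f\in\lip(X)$ with a maximizing measure in $\n$. If $\n$ is closed then so is $\lip^\n$, by compactness.
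\end{notation}

The next lemma is known (see \cite{YH,BZ} and \cite[\S6]{HJXZ}). We include a proof that needs only continuity of $T$.

\begin{lem}\label{locking}
If $f\in\lip(X)$ has a periodic maximizing measure, then $f$ lies in the closure of $P(X,T)$.
\end{lem}
\begin{proof}
Let the measure be $\nu$, supported on an orbit $O$ of period $q$. Choose $\delta>0$ such that, whenever $y\in O$ and $d(x,y)<\delta$, the point $T^iy$ is a nearest point of $O$ to $T^ix$ for $0\le i<q$. Treating $d(x,O)<\delta$ and $d(x,O)\ge\delta$ separately gives
\[
S_qg(x)-q\int g\,d\nu\le|g|\Big(\sum_{i=0}^{q-1}d(T^ix,O)+\frac{qD}{\delta}\,d(x,O)\Big)
\]
for all $g\in\lip(X)$ and $x\in X$. Hence every $\lambda\in\m(X,T)$ satisfies
\[
\int g\,d\lambda-\int g\,d\nu\le|g|\,(1+D/\delta)\int d(\cdot,O)\,d\lambda .
\]
So $\nu$ is the unique maximizing measure of $f-\epsilon\,d(\cdot,O)+g$ whenever $|g|(1+D/\delta)<\epsilon$. Thus $f-\epsilon\,d(\cdot,O)\in P(X,T)$ for all $\epsilon>0$.
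\end{proof}

We use two classical recurrence theorems. They are usually stated for invertible systems, and the general case follows by passing to the natural extension.

\begin{lem}\label{recurrence}
Let $\tau$ be an ergodic transformation of a probability space $(Z,m)$, and let $m(E)>0$.
\begin{itemize}
\item[(a)] {\rm(Kac)} The first return time $R$ to $E$ satisfies $\int_ER\,dm=1$.
\item[(b)] {\rm(Atkinson \cite{Atk})} If $\varphi\in L^1(m)$ has integral zero and $\epsilon>0$, then for almost every $z\in E$ there are infinitely many $n$ with $\tau^nz\in E$ and $\big|\sum_{i<n}\varphi(\tau^iz)\big|<\epsilon$.
\end{itemize}
\end{lem}

\section{A convex perturbation}\label{perturb}

The following result holds in every dynamical system.

\begin{prop}\label{convex}
Let $f\in\lip(X)$ and $\epsilon>0$. There are $h\in\lip(X)$ with $\|h-f\|\le6(D+1)\epsilon$, and non-empty sets $F_N\subseteq X$ of cardinality at most $N$, for $N\in\N$, with the following property. If $\mu$ is maximizing for $h$, and $\nu\in\m(X,T)$ is supported on at most $n$ points, then
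\begin{equation}\label{key}
\beta(h)-\int h\,d\nu\ \ge\ \epsilon\sum_{N\ge n}N^{-3/2}\int_0^D\mu\{d(\cdot,F_N)>t\}^2\,dt .
\end{equation}
\end{prop}
\begin{proof}
For a finite non-empty $F\subseteq X$ and a probability measure $\lambda$, put
\[
\Psi(F,\lambda):=\int_0^D\lambda\{d(\cdot,F)\le t\}^2\,dt
=D-\iint\max\big(d(x,F),d(y,F)\big)\,d\lambda(x)\,d\lambda(y).
\]
The second expression is continuous in $\lambda$, and $1$-Lipschitz in $F$ for the Hausdorff distance. So the maximum $\Phi_N(\lambda)$ of $\Psi(F,\lambda)$, over sets $F$ with at most $N$ points, is attained and is continuous in $\lambda$. It lies in $[0,D]$, and equals $D$ if $\lambda$ is supported on at most $N$ points.

Let $\mu_0$ maximize the continuous functional
\[
\lambda\mapsto\int f\,d\lambda+\epsilon\sum_{N\ge1}N^{-3/2}\,\Phi_N(\lambda)
\]
on $\m(X,T)$. Choose $F_N$ attaining $\Phi_N(\mu_0)$, and define
\[
u_N(t):=\mu_0\{d(\cdot,F_N)\le t\},\qquad g_N(x):=2\int_{d(x,F_N)}^Du_N(t)\,dt .
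\]
Then $\|g_N\|\le2(D+1)$, so $h:=f+\epsilon\sum_NN^{-3/2}g_N$ satisfies the required norm bound.

Let $\lambda\in\m(X,T)$, and put $v_N(t):=\lambda\{d(\cdot,F_N)\le t\}$. By Fubini's theorem, $\int g_N\,d\lambda=2\int_0^Du_Nv_N\,dt$. Also $\Phi_N(\mu_0)=\int_0^Du_N^2\,dt$, so the choice of $\mu_0$ gives
\[
\int f\,d\mu_0-\int f\,d\lambda\ge\epsilon\sum_NN^{-3/2}\Big(\Phi_N(\lambda)-\int_0^Du_N^2\,dt\Big).
\]
Adding the contributions of the $g_N$, we obtain
\begin{equation}\label{gain}
\int h\,d\mu_0-\int h\,d\lambda\ge\epsilon\sum_NN^{-3/2}\Big(\Phi_N(\lambda)+\int_0^D(u_N^2-2u_Nv_N)\,dt\Big).
\end{equation}
Since $\Phi_N(\lambda)\ge\int_0^Dv_N^2\,dt$, the $N$th bracket is at least $\int_0^D(u_N-v_N)^2\,dt\ge0$. Therefore $\mu_0$ is maximizing for $h$, and every $h$-maximizing $\mu$ satisfies $\mu\{d(\cdot,F_N)\le t\}=u_N(t)$ for almost every $t$.

Finally take $\lambda=\nu$. For $N\ge n$ we have $\Phi_N(\nu)=D$ and $v_N\le1$, so the $N$th bracket in \eqref{gain} is at least $\int_0^D(1-u_N)^2\,dt$. This proves \eqref{key}.
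\end{proof}

\section{Marked orbits and the structural theorem}\label{structure}

Throughout this section $\eta:=1/100$. We first place the closable measures in countably many closed sets.

\begin{notation}
For $K\in\N$, let $\Omega_K$ be the set of $(x,\omega)\in X\times\{0,1\}^{\N_0}$ such that $(T^ax,b-a)$ is $K$-closable whenever $a<b$ and $\omega_a=\omega_b=1$. Let $\wT:=T\times\sigma$, where $\sigma$ is the shift, so that $\wT(\Omega_K)\subseteq\Omega_K$. Let $\pi:\Omega_K\to X$ be the projection, and $\Lambda:=\{\omega_0=1\}\subseteq\Omega_K$. Define
\[
\n_K:=\{\pi_*m:\ m\in\m(\Omega_K,\wT),\ m(\Lambda)\ge1-\eta\}.
\]
If $z\in\Lambda$, $n\ge1$ and $\wT^nz\in\Lambda$, we call $(z,n)$ a \emph{marked return}, and $d(\pi z,\pi\wT^nz)$ its \emph{distance}.
\end{notation}

\begin{lem}\label{closed}
Each $\n_K$ is closed, and every closable measure lies in some $\n_K$.
\end{lem}
\begin{proof}
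For fixed $n$, the set of $x$ for which $(x,n)$ is $K$-closable is closed, since the fixed point set of $T^n$ is compact. So $\Omega_K$ is compact. As $\Lambda$ is open and closed in $\Omega_K$, the set $\n_K$ is compact.

If $\mu,K,x,G$ are as in Definition \ref{closable}, then $(x,1_G)\in\Omega_K$. Take a weak$^*$ limit $m$ of its empirical measures, along times realising the upper density of $G$. Then $m$ is invariant, $\pi_*m=\mu$, and $m(\Lambda)\ge1-\eta$.
\end{proof}

Closing a marked return of a maximizing measure produces a nearly optimal periodic orbit:

\begin{lem}\label{neutral}
Let $h\in\lip(X)$, and let $m\in\m(\Omega_K,\wT)$ be ergodic, with $\pi_*m$ maximizing for $h$. For $m$-almost every $z\in\Lambda$, and every marked return $(z,n)$ of distance $\delta<1/K$, there is $\nu\in\m(X,T)$ supported on at most $n$ points such that
\begin{equation}\label{deficit}
\beta(h)-\int h\,d\nu\le\frac{2K|h|\,\delta}{n}.
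\end{equation}
\end{lem}
\begin{proof}
Put $\varphi:=h-\beta(h)$. Consider any marked return $(z,n)$ of distance $\delta<1/K$. Let $x=\pi z$, and let $p$ be as in \eqref{closing}. Then $S_n\varphi(p)\le0$ and $|S_n\varphi(x)-S_n\varphi(p)|\le K|h|\delta$, so
\begin{equation}\label{upper}
S_n\varphi(x)\le K|h|\,\delta .
\end{equation}

Apply Lemma \ref{recurrence}(b) to $\varphi\circ\pi$ and the sets $\Lambda\cap\pi^{-1}B$, with $B$ in a countable base of $X$. For almost every $z\in\Lambda$, it provides $n_j\to\infty$ such that $\wT^{n_j}z\in\Lambda$, $T^{n_j}x\to x$ and $S_{n_j}\varphi(x)\to0$. The marked returns $(\wT^nz,n_j-n)$ have distances tending to $\delta$, so applying \eqref{upper} to them gives
\[
-S_n\varphi(x)=\lim_{j\to\infty}S_{n_j-n}\varphi(T^nx)\le K|h|\,\delta .
\]
Hence $S_n\varphi(p)\ge-2K|h|\delta$, and we take $\nu$ to be the periodic measure of $p$.
\end{proof}

The following is the main step.

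\begin{prop}\label{periodic}
Let $h$ be as in Proposition \ref{convex}. If $h$ has a maximizing measure in some $\n_K$, then it has a periodic maximizing measure.
\end{prop}
\begin{proof}
Passing to an ergodic component, we find an ergodic $m\in\m(\Omega_K,\wT)$ with $m(\Lambda)\ge1-\eta$ such that $\mu:=\pi_*m$ is maximizing for $h$. Suppose $\mu$ is not periodic. Being ergodic, it then has no atoms. Discard the null set of Lemma \ref{neutral}, together with all its preimages under $\wT$.

For $r>0$, let $Q(r)$ be the least cardinality of a set $F\subseteq X$ with $\mu\{d(\cdot,F)>r\}\le\eta$. The function $Q$ is finite and non-increasing, and $Q(r)\to\infty$ as $r\to0$ because $\mu$ has no atoms.

\smallskip
\emph{Step 1: marked returns are long.} We claim there is $r_1>0$ such that, for $0<r\le r_1$,
\begin{equation}\label{long}
(1+\eta)\,n\ge Q(r/2)\quad\text{for every marked return $(z,n)$ of distance at most $4r$.}
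\end{equation}
Let $r<\min(D,1/(4K))$, and suppose that $(z,n)$ violates \eqref{long}. By \eqref{key} and \eqref{deficit},
\begin{equation}\label{both}
\epsilon\sum_{N\ge n}N^{-3/2}\int_0^D\mu\{d(\cdot,F_N)>t\}^2\,dt\le\frac{8K|h|\,r}{n}.
\end{equation}
There are at least $\eta n$ integers $N$ in $[n,(1+\eta)n]$. Each is less than $Q(r/2)$, so satisfies $\mu\{d(\cdot,F_N)>t\}>\eta$ for $t\le r/2$. Therefore
\[
\epsilon\cdot\eta n\cdot(2n)^{-3/2}\cdot\frac{\eta^2r}{2}\le\frac{8K|h|\,r}{n}.
\]
This forces $n\le n_0$, for an integer $n_0$ independent of $r$ and $z$. The term $N=n_0$ in \eqref{both} is a positive constant, since $\mu(F_{n_0})=0$. So \eqref{both} bounds $r$ away from zero, proving the claim.

\smallskip
\emph{Step 2: most marked returns are as short as possible.} Let $0<r\le r_1$ and $q:=Q(r)$, and let $F$ be a set attaining $Q(r)$. The set $E:=\{z\in\Lambda:d(\pi z,F)\le r\}$ has $m(E)\ge1-2\eta$. Divide it into $q$ Borel cells, according to a nearest point of $F$ to $\pi z$. Let $R_r(z)$ be the first return time of $z\in E$ to its own cell. Then $(z,R_r(z))$ is a marked return of distance at most $2r$. By \eqref{long} and Lemma \ref{recurrence}(a),
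\begin{equation}\label{kac}
R_r\ge\frac{Q(r/2)}{1+\eta}\ge\frac{q}{1+\eta},\qquad\int_ER_r\,dm\le q .
\end{equation}
The first consequence of \eqref{kac} is that $Q$ grows slowly:
\begin{equation}\label{slow}
Q(r/2)\le\frac{1+\eta}{1-2\eta}\,Q(r)\le1.04\,Q(r).
\end{equation}
The second is that the non-negative function $R_r-q/(1+\eta)$ has integral at most $3\eta q$ over $E$. By Markov's inequality, $R_r>1.1\,q$ on a set of measure at most $30\eta$. Hence
\[
E_r:=\{z\in E:\ Q(r)/1.01\le R_r(z)\le1.1\,Q(r)\}
\]
satisfies $m(E_r)\ge1-32\eta>1/2$.

\smallskip
\emph{Step 3: comparison of two scales.} Put $q:=Q(r_1)$, and let $r_2$ be the largest number of the form $2^{-k}r_1$, $k\in\N$, with $Q(r_2)\ge1.2\,q$. By \eqref{slow}, $Q(r_2)<1.25\,q$. Choose $z\in E_{r_1}\cap E_{r_2}$, and put $n_i:=R_{r_i}(z)$. Then
\[
0.99\,q\le n_1\le1.1\,q,\qquad1.18\,q\le n_2\le1.38\,q,
\]
so $0<n_2-n_1<0.4\,q$. But $(\wT^{n_1}z,n_2-n_1)$ is a marked return of distance at most $2r_1+2r_2\le4r_1$. So \eqref{long} gives $1.01\,(n_2-n_1)\ge Q(r_1/2)\ge q$, a contradiction.
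\end{proof}

We can now prove the structural theorem.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{closed}, the closed sets $\lip^{\n_K}\setminus P(X,T)$, $K\in\N$, cover $\C(X,T)\setminus P(X,T)$. Suppose one of them contains a non-empty open set $U$. Applying Proposition \ref{convex} to some $f\in U$, with $\epsilon$ small, gives $h\in U$. By Proposition \ref{periodic}, $h$ has a periodic maximizing measure. By Lemma \ref{locking}, $U$ then meets $P(X,T)$, a contradiction. So each of these closed sets is nowhere dense.
\end{proof}

\section{Symbolic dynamics}\label{shifts}

\begin{notation}
A \emph{shift space} is a closed set $X\subseteq A^\N$ with $\sigma(X)=X$, where $A$ is finite. For a fixed $\alpha\in(0,1)$ we put $d(x,y)=\alpha^k$, where $k$ is the length of the longest common prefix of $x$ and $y$. Write $x_{(a,b]}:=x_{a+1}\cdots x_b$, and let $[w]$ be the cylinder set of a word $w$. The \emph{follower set} $F_X(w)$ of an allowed word $w$ consists of the words $t$ such that $wt$ is allowed. The \emph{Markov boundary} $\partial_MX$ \cite{Tho} is the set of $x\in X$ such that $\{F_X(uw):uw\text{ is allowed}\}$ is infinite for every word $w$ appearing in $x$.
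\end{notation}

If $p=(x_{(0,n]})^\infty$, then $d(\sigma^ix,\sigma^ip)\le\alpha^{n-i}d(x,\sigma^nx)$ for $0\le i<n$. So
\begin{equation}\label{symclosing}
\sum_{i=0}^{n-1}d(\sigma^ix,\sigma^ip)\le\frac{\alpha}{1-\alpha}\,d(x,\sigma^nx),
\end{equation}
and to close the segment $(x,n)$ it suffices to know that $p\in X$.

\begin{defn}\label{liftdefn}
Consider a countable directed graph, with edges labelled by $A$, in which every finite path reads an allowed word of $X$. A measure $\mu\in\m(X,\sigma)$ is \emph{liftable} if, for some such graph, it is the law of the labels at positive times under a shift-invariant probability measure on bi-infinite paths.
\end{defn}

\begin{prop}\label{lift}
Every ergodic liftable measure is closable.
\end{prop}
\begin{proof}
Let $x=(x_i)_{i\in\Z}$ be the label sequence of the random path. Its law is the natural extension of $\mu$, so is ergodic. Let $v_i$ be the vertex between the edges labelled $x_i$ and $x_{i+1}$, and let $\rho_i$ be the conditional law of $v_i$ given $x$. Thus $\rho_i=\rho_0\circ\sigma^i$.

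Choose $c>0$ such that, with probability greater than $0.995$, $\rho_0$ has an atom of mass greater than $c$. By martingale convergence, there are $N\in\N$ and a function $\rho'$ of $x_{(-N,N]}$ such that $\|\rho_0-\rho'\|_1<c/2$ with probability greater than $0.995$. Fix a typical $x$. The set $G'$ of times $i\ge N$ at which both events hold for $\sigma^ix$ has density greater than $0.99$.

Let $a<b$ lie in $G'$, with $x_{(a-N,a+N]}=x_{(b-N,b+N]}$. Then $\|\rho_a-\rho_b\|_1<c$. Put $w:=x_{(a,b]}$, and choose a vertex $v$ with $\rho_a(v)>c$. Let $W$ be the set of endpoints of paths that start at $v$ and read $w^k$ for some $k\ge1$. If $v_a\in W\cup\{v\}$ then $v_b\in W$, so $\rho_b(W)\ge\rho_a(W\cup\{v\})$. This forces $v\in W$, since otherwise $\rho_b(W)-\rho_a(W)>c$. So some power of $w$ labels a closed path, and $w^\infty\in X$.

The word $x_{(a-N,b+N]}$ has period $b-a$, so $(x_{(a-N,b-N]})^\infty$ lies in the orbit of $w^\infty$, hence in $X$. By \eqref{symclosing}, Definition \ref{closable} is satisfied by the point $(x_i)_{i\ge1}$, the set $G:=G'-N$, and any integer $K\ge\max(\alpha^{-2N},\alpha/(1-\alpha))$.
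\end{proof}

Theorem \ref{symbolic} follows at once from Theorem \ref{main} and Proposition \ref{lift}. To compare it with \cite{HJXZ}, we use a minimal follower set, as is done there.

\begin{lem}\label{boundary}
Every ergodic measure not supported on $\partial_MX$ is liftable.
\end{lem}
\begin{proof}
There is a word $w$ with $\mu[w]>0$ for which there are only finitely many sets $F_X(uw)$. Among the words $uw$ with $\mu[uw]>0$, choose a word $v$ whose follower set is minimal under inclusion. If $\mu[svt]>0$ then $F_X(sv)=F_X(v)$, and hence $F_X(svt)=F_X(vt)$.

In the natural extension of $\mu$, almost every $x$ contains $v$ infinitely often in the past. So for each $i$, the set $F_X(x_{(j,i]})$ is eventually constant as $j\to-\infty$. These limits define a shift-equivariant lift of $x$ to the countable graph whose vertices are the follower sets, and which has an edge labelled $a$ from $F_X(u)$ to $F_X(ua)$ whenever $ua$ is allowed.
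\end{proof}

\begin{rem}
Let $B$ be the closed set of functions with a maximizing measure supported on $\partial_MX$. By Lemma \ref{boundary} and Theorem \ref{symbolic}, the open set $\lip(X)\setminus(B\cup\overline{P(X,\sigma)})$ is meagre, hence empty. So $P(X,\sigma)\cup\operatorname{int}B$ is dense, which is \cite[Thm.~9.13]{HJXZ}.
\end{rem}

The alphabet of a \emph{Dyck shift} \cite{Kri} consists of opening and closing brackets of at least two types. A \emph{Motzkin shift} has some neutral symbols as well. In a word, pair the brackets in the usual nested way, ignoring types and neutral symbols. The word is allowed if each pair consists of brackets of the same type. Any allowed word can be preceded by arbitrarily long strings of opening brackets that remain unpaired, and these produce infinitely many follower sets. So $\partial_MX=X$.

\begin{proof}[Proof of Theorem \ref{dyck}]
Let $\xi(x)$ be $1$, $-1$ or $0$ according as $x_1$ is opening, closing or neutral.

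We first claim that an ergodic $\mu$ is liftable if either $\int\xi\,d\mu\neq0$, or the sums $S_n\xi$ are essentially bounded uniformly in $n$. Consider the graph whose vertices are finite stacks of opening brackets. An opening bracket is pushed, and a closing bracket pops a bracket of its own type. Closing brackets at the empty stack, and neutral symbols at any stack, label loops. Every path reads an allowed word. If $\int\xi\,d\mu<0$, or the sums are bounded, then in the natural extension the sums of $\xi$ over the time intervals $(-n,0]$ are almost surely bounded above. So at each time only finitely many earlier brackets are still open, and recording them lifts $\mu$. If $\int\xi\,d\mu>0$, apply the same argument after reversing time and exchanging opening and closing brackets. This proves the claim.

Next, cut an allowed word where the partial sums of $\xi$ are smallest. This writes it as $uv$, where $u$ has no unpaired opening bracket and $v$ has no unpaired closing bracket. So $u^\infty$ and $v^\infty$, when defined, lie in $X$. By \eqref{symclosing},
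\begin{equation}\label{bounded}
S_ng\le n\beta(g)+\frac{2\alpha}{1-\alpha}\,|g|\qquad\text{for all }g\in\lip(X),\ n\in\N .
\end{equation}

Let $H$ be the closed set of functions having a maximizing measure with $\int\xi\,d\mu=0$. If $f\notin H$, then $f\in\C(X,\sigma)$ by the claim and Proposition \ref{lift}. Suppose instead that $f\in\operatorname{int}H$, and let $\mu$ be an ergodic maximizing measure for $f$. We show that $\mu$ is liftable, and may assume that $\int\xi\,d\mu=0$.

For small $s>0$ we have $f\pm s\xi\in H$, so $\beta(f\pm s\xi)\le\beta(f)$. The functions $\varphi_\pm:=f-\beta(f)\pm s\xi$ have $\mu$-integral zero, and by \eqref{bounded} their Birkhoff sums are bounded above by a constant $C>0$. We now argue as in \cite{Mor07}. The functions $V_\pm:=\sup_{n\ge0}S_n\varphi_\pm$ take values in $[0,C]$ and satisfy $V_\pm\ge\varphi_\pm+V_\pm\circ\sigma$. Both sides have the same integral, so equality holds almost everywhere. Therefore $|S_n\varphi_\pm|\le C$, and so $|S_n\xi|\le C/s$, almost everywhere. By the claim, $\mu$ is liftable.

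So $\C(X,\sigma)$ contains the complement of the nowhere dense set $H\setminus\operatorname{int}H$, and Corollary \ref{iff} applies.
\end{proof}

\section{Hyperbolic measures}\label{pesin}

The $\gamma$-H\"older functions are the Lipschitz functions for the metric $d^\gamma$. So Theorem \ref{smooth} follows from Theorem \ref{main}, Corollary \ref{iff}, and the next result. It is a form of Katok's closing lemma \cite{Kat}, which we prove because we need the linear bound \eqref{closing} and allow critical points.

\begin{prop}\label{katok}
In a smooth system, every hyperbolic ergodic measure is closable for the metric $d^\gamma$, for all $0<\gamma\le1$.
\end{prop}
\begin{proof}
We may assume that the measure $\mu$ is not periodic. In the interval case, extend $T$ to a $C^{1+\theta}$ map of a circle. Let $(Z,m,\tau)$ be the natural extension of $\mu$, with projection $z\mapsto x(z)$.

The Oseledets--Pesin theory of Lyapunov norms (see \cite[Ch.~3]{BP}) provides $\kappa>0$, a measurable function $\ell\ge1$, and, on an invariant set of full measure, a $DT$-invariant splitting $E^s_z\oplus E^u_z$ and a norm $|\cdot|_z$ on the tangent space at $x(z)$, such that
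\begin{gather*}
\|v\|\le|v|_z=|v^s|_z+|v^u|_z\le\ell(z)\|v\|,\qquad\ell(\tau^{\pm1}z)\le e^{\theta\kappa}\ell(z),\\
|DTv^s|_{\tau z}\le e^{-2\kappa}|v^s|_z,\qquad|DTv^u|_{\tau z}\ge e^{2\kappa}|v^u|_z .
\end{gather*}
Here $\|\cdot\|$ is the Riemannian norm. The space $E^s_z$ consists of the vectors that contract exponentially in forward time, so it depends only on $x(z)$.

By Lusin's theorem there is a compact set $\Gamma\subseteq X$ with $\mu(\Gamma)>0.995$ on which $E^s$ is continuous. We may assume that $\Gamma$ contains no periodic point and, in the interval case, no endpoint. Choose $\ell_0$ so that $\Lambda:=\{z:x(z)\in\Gamma,\ \ell(z)\le\ell_0\}$ has measure greater than $0.99$.

Let $z,\tau^nz\in\Lambda$, and put $x_i:=T^ix(z)$ and $r:=d(x_0,x_n)$. Below, $C$ denotes constants independent of $z$ and $n$. If $r$ is small then $n$ is large, since $\Gamma$ is compact and has no periodic point. Put $k_i:=\min(i,n-i)$ and $|\cdot|_i:=|\cdot|_{\tau^iz}$, so that $|v|_i\le\ell_0e^{\theta\kappa k_i}\|v\|$. On sequences $v=(v_i)_{i=0}^n$, with $v_i$ a tangent vector at $x_i$, use the norm $\|v\|_*:=\max_ie^{\kappa k_i}|v_i|_i$.

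Let $J$ be the derivative of $\exp_{x_0}^{-1}\circ\exp_{x_n}$ at $0$, and define a linear operator $L$ on these sequences by
\[
(Lv)_0:=v_0-Jv_n,\qquad(Lv)_i:=v_i-D_{x_{i-1}}T\,v_{i-1}\quad(1\le i\le n).
\]
We claim that $\|v\|_*\le C\|Lv\|_*$ when $r$ is small. Put $w:=Lv$. Iterate stable components forwards and unstable components backwards. Since $|k_i-k_j|\le|i-j|$, summing geometric series gives
\begin{equation}\label{su}
\begin{aligned}
|v_i^s|_i&\le e^{-2\kappa i}|v_0^s|_0+Ce^{-\kappa k_i}\|w\|_*,\\
|v_i^u|_i&\le e^{-2\kappa(n-i)}|v_n^u|_n+Ce^{-\kappa k_i}\|w\|_* .
\end{aligned}
\end{equation}
On $\Lambda$ the angle between $E^s$ and $E^u$ is bounded below. As $r\to0$, the map $J$ becomes uniformly close to an isometry, and $J^{-1}E^s_z$ becomes uniformly close to $E^s_{\tau^nz}$. So $b:=|v_0^s|_0+|v_n^u|_n$ is at most $C\|v_0^s-Jv_n^u\|$. But $v_0^s-Jv_n^u=w_0-v_0^u+Jv_n^s$, so \eqref{su} gives $b\le C\|w\|_*+Ce^{-2\kappa n}b$. Since $n$ is large, $b\le C\|w\|_*$, and the claim follows from \eqref{su}. In particular $L$ is invertible, with $\|L^{-1}\|\le C$.

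The points $\exp_{x_i}v_i$ form a closed orbit if $Lv=\mathcal E(v)$, where
\begin{align*}
\mathcal E(v)_0&:=\exp_{x_0}^{-1}(\exp_{x_n}v_n)-Jv_n,\\
\mathcal E(v)_i&:=\exp_{x_i}^{-1}(T\exp_{x_{i-1}}v_{i-1})-D_{x_{i-1}}T\,v_{i-1}\quad(1\le i\le n).
\end{align*}
We have $\|\mathcal E(0)\|_*\le\ell_0r$. On the ball $\|v\|_*\le\rho$, with $\rho$ small, the $i$th component of $\mathcal E$ has Riemannian Lipschitz constant at most $C(\rho e^{-\kappa k_i})^\theta$. This offsets the factor $\ell_0e^{\theta\kappa k_i}$, so $\mathcal E$ is $C\rho^\theta$-Lipschitz for $\|\cdot\|_*$ on that ball.

Take $\rho:=2\|L^{-1}\|\ell_0r$. For $r$ small, $L^{-1}\mathcal E$ is then a contraction of the ball into itself. Its fixed point gives $p=T^np$ with
\[
d(x_i,T^ip)\le Cr\,e^{-\kappa k_i}\qquad(0\le i\le n).
\]
For $r$ small we have $p\in X$, by the hypothesis on $X$, or in the interval case because $\Gamma$ avoids the endpoints. Summing the $\gamma$th powers gives \eqref{closing} for $d^\gamma$. Finally, take a typical $z$, and let $G:=\{i\ge0:\tau^iz\in\Lambda\}$ in Definition \ref{closable}.
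\end{proof}

\begin{proof}[Proof of Corollary \ref{smoothcor}]
(a) A rational map of degree at least two has finitely many periodic orbits outside its Julia set, so its restriction to the Julia set is a smooth system. Under the topological Collet--Eckmann condition, every invariant measure on the Julia set has positive Lyapunov exponent \cite{PRS}. The same holds for the non-periodic ergodic measures of a Collet--Eckmann S-unimodal map with non-flat critical point \cite{NS,BK}. Now apply Theorem \ref{smooth}.

(b) In each case an ergodic measure of positive entropy is hyperbolic, by Ruelle's inequality \cite{Rue}, applied for surface diffeomorphisms to both $T$ and $T^{-1}$. A function with a maximizing measure of positive entropy has an ergodic one, so it satisfies neither alternative of Theorem \ref{smooth}.
\end{proof}

\section{Limits of the structural theorem}\label{limits}

The non-closable alternative cannot be removed, since TPO fails for the magic Morse shift \cite{HJXZ} and for Sturmian beta-shifts \cite{HJXZ2}. Nor can the sum in \eqref{closing} be replaced by a maximum. Indeed, on a full shift whose metric is a decreasing function of the length of the common prefix, every segment closes with $\max_{i<n}d(\sigma^ix,\sigma^ip)\le d(x,\sigma^nx)$. Yet Jiang, Li \& Sun \cite{JLS} found such a metric for which TPO fails.

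It remains to show that the exceptional set in Theorem \ref{main} need not lie in the closure of $P(X,T)$.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $Y\subseteq\{0,1\}^\N$ be a Sturmian shift, with invariant measure $\mu_Y$, and put $c:=(1-\alpha)/2$. Enumerate the periodic orbits of $\{0,1\}^\N$ as $O_k$, with measures $\nu_k$, and put $b_k:=\int d(\cdot,Y)\,d\nu_k>0$. Choose irrational numbers $e_k\to0$ with $0<e_k<cb_k/2$.

Let $X_k\subseteq\{0,1,2\}^\N$ consist of those sequences in which the positions of the symbol $2$ follow the Sturmian shift of frequency $e_k$, and from which deleting every $2$ leaves a point of $O_k$. This is a shift space without periodic points. Let $X$ be the closure of the union of $\{0,1\}^\N$ and all the $X_k$. The points added by taking the closure contain at most one $2$. So every ergodic measure on $X$ is supported on $\{0,1\}^\N$ or on some $X_k$, and the periodic measures are exactly the $\nu_k$.

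Let $g\in\lip(X)$. Inserting one $2$ changes a Birkhoff sum of $g-\int g\,d\nu_k$ by at most $|g|(1+\alpha+\alpha^2+\cdots)$. Hence every invariant measure $\lambda$ on $X_k$ satisfies $\lambda[2]=e_k$ and
\begin{equation}\label{insert}
\Big|\int g\,d\lambda-\int g\,d\nu_k\Big|\le\frac{e_k|g|}{1-\alpha}.
\end{equation}
Let $U:=\{1_{[2]}+g:|g|<1-\alpha\}$. By \eqref{insert}, each function in $U$ has larger integral against $\lambda$ than against $\nu_k$. So no function in $U$ has a periodic maximizing measure.

Now let $f:=1_{[2]}-c\,d(\cdot,Y)\in U$. For $\lambda$ supported on $X_k$, \eqref{insert} gives $\int f\,d\lambda\le\frac32e_k-cb_k<0$. On $\{0,1\}^\N$ we have $f\le0$, with equality precisely on $Y$. So $\mu_Y$ is maximizing for $f$. It is closable, by \eqref{symclosing}, because $X$ contains $\{0,1\}^\N$.
\end{proof}

\begin{rem}
We have not determined whether the density $0.99$ in Definition \ref{closable} can be replaced by any positive density, or whether $\C(X,T)\setminus P(X,T)$ is always nowhere dense. Our argument is one of Baire category, and does not give prevalence in the sense of \cite{HKL}.
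\end{rem}

\end{document}
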